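\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Minimax rates for manifold deconvolution\\ at every noise level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A manifold of H\"older smoothness $s$ is to be recovered from $n$ of its points, each blurred by an additive error of known law and size $\sigma$. We determine the minimax Hausdorff risk up to constants that depend neither on $n$ nor on $\sigma\in[0,1]$. For Gaussian errors of fixed size the rate is $(\log n)^{-s/2}$ if the manifold may be unbounded and $(\log\log n/\log n)^s$ if it lies in a given ball. The case $s=2$ closes the gap between the upper and lower bounds of Genovese, Perone-Pacifico, Verdinelli and Wasserman (2012). For a class of ordinary smooth errors the rate is polynomial and depends on the codimension. The sampling density need not be smooth. The estimator is built from translation classes of linear functionals, to which the deconvolution operator is applied as a Fourier multiplier.
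\end{abstract}

\section{Introduction}

Let $G$ be a probability measure on $\R^D$ whose support $M$ is an unknown submanifold of dimension $1\le d<D$. We observe
\begin{equation}\label{eqModel}
 Y_j=X_j+\sigma\eps_j,\qquad j=1,\dots,n,
\end{equation}
where the $X_j$ have law $G$, the errors $\eps_j$ have a known density $f_\eps$ on $\R^D$, the level $\sigma\in[0,1]$ is known and all variables are independent. The task is to estimate $M$ in Hausdorff distance. We prove two results. The first is a risk bound for an explicit estimator, valid for every smoothness $s>1$ of $M$ and uniformly in $\sigma$. The second is a lower bound of the same order.

Genovese, Perone-Pacifico, Verdinelli and Wasserman \cite{GPVW} posed this minimax problem for standard Gaussian errors and manifolds of positive reach, which corresponds to $s=2$. They proved a lower bound of order $(\log n)^{-1}$ and upper bounds of order $(\log n)^{-(1-\delta)/2}$ for $\delta>0$, leaving the rate open. Their manifolds may be unbounded, and the loss is measured in a compact window. We show that $(\log n)^{-1}$ is the correct rate in this situation. For manifolds contained in a given ball the rate is faster, namely $(\log\log n/\log n)^2$. If $\sigma$ decreases with $n$, the risk passes from these logarithmic rates to a regression rate and finally to the noiseless rate. Our bounds match throughout, including the transitions.

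Among the many papers on manifold estimation, the following are closest to ours. Without noise the rate is $(\log n/n)^{s/d}$; see Kim and Zhou \cite{KZ} for $s=2$ and Aamari and Levrard \cite{AL} for the upper bound by local polynomials. Bounded errors that are perpendicular or nearly perpendicular to $M$ are treated in \cite{GPVW2,PS}, and uniform samples from a tube in \cite{AS}. For small Gaussian errors, Fefferman, Ivanov, Lassas and Narayanan \cite{FILN} reach an accuracy of order $\sigma^2$. Yao, Su, Li and Yau \cite{YSLY} reach $\sigma^2\log(1/\sigma)$ with about $\sigma^{-d-3}$ observations. Large Gaussian errors are considered in \cite{FILN2} under an additional geometric condition. Capitao-Miniconi, Gassiat and Leh\'ericy \cite{CGL} estimate compact supports at the rate $1/\log n$, up to powers of $\log\log n$, and allow an unknown error law under structural assumptions. To our knowledge, matching bounds for smooth manifolds in model \eqref{eqModel} have not been available for any fixed $\sigma>0$.

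Our estimator shares a device with the treatment of linear functionals in scalar deconvolution by S\"ohl and Trabs \cite{ST}. They estimate all translates of a functional at once by moving the deconvolution operator onto the test function, where it acts as a Fourier multiplier. The smoothness of the test function then pays for the ill-posedness, and little is required of the unknown law. Their theorem needs a bounded density, but the principle suits a singular law like $G$. We look for very smooth test functions whose integrals locate $M$ much more precisely than their resolution $h$ suggests. A band-limited weight, multiplied by a monomial and by the signed residual from a polynomial patch, turns out to locate $M$ to order $h^s$. The construction combines the patches of \cite{AL} with deconvolved local moments, which are familiar from regression with errors in variables \cite{FT,DFC}. For bounded manifolds we also use unbiased estimators of moments \cite{Ste}. These give the resolution $\log\log n/\log n$, as they do for Gaussian mixtures in Wu and Yang \cite{WY}.

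Section~\ref{secUpper} introduces the estimator and states the risk bound. Section~\ref{secOpt} is devoted to optimality. The proofs are in Sections~\ref{secProofUpper} and~\ref{secProofLower}, and the Appendix collects the standard tools they use.

\section{Rates of convergence}\label{secUpper}

\subsection{The estimator}

Fix $s>1$, $L\ge1$ and $r_0\in(0,1]$, and put $\ell:=\lceil s\rceil-1$ and $q:=D-d$. We write $B(x,r)$ for open balls, $\B$ for the closed unit ball of $\R^D$ and $\jb x:=(1+|x|^2)^{1/2}$. The Fourier transform is $\F f(\xi):=\int e^{i\xi\cdot x}f(x)\dd x$, and $\varphi_\eps:=\F f_\eps$. The generic constant $C$ and the constants in $\lesssim$ and $\sim$ depend only on $d,D,s,L,r_0$ and $f_\eps$.

A \emph{patch} is a triple $\tau=(p,O,P)$. Here $p\in\B$, the matrix $O$ is orthogonal, and $P:\R^d\to\R^q$ is a polynomial map of degree at most $\ell$ with coefficients in $[-L,L]$, which vanishes at zero together with its first derivative. The \emph{residual} of $x\in\R^D$ is
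\[
 r_\tau(x):=v-P(u),\qquad\text{where }(u,v)=O^\top(x-p)\in\R^d\times\R^q.
\]
Given a bandwidth $h\in(0,1]$, let $\T$ be an $h^s$-net of the set of patches with $|\T|\lesssim h^{-C}$.

Let $w$ be a strictly positive Schwartz function with $\F w$ supported in $\B$. For instance, take a real $w_0\ne0$ with $\F w_0\in C_c^\infty(B(0,1/2))$ and convolve $w_0^2$ with a Gaussian density. With $z:=(x-p)/h$ we define the test functions
\[
 \zeta_{\tau,*}(x):=w(z),\qquad
 \zeta_{\tau,\alpha}(x):=w(z)z^\alpha r_\tau(x),\quad\alpha\in\mathbb N_0^D,\ |\alpha|\le\ell.
\]
For $a=*$ or $a=\alpha$, the corresponding functional and its estimator are
\begin{equation}\label{eqTheta}
 \theta_{\tau,a}:=\frac1{h^d}\int\zeta_{\tau,a}\dd G,\qquad
 \widehat\theta_{\tau,a}:=\frac1{nh^d}\sum_{j=1}^n
 \F^{-1}\Big[\frac{\F\zeta_{\tau,a}}{\varphi_\eps(-\sigma\,\cdot)}\Big](Y_j).
\end{equation}
Vector-valued functions are treated componentwise. We keep the base points of those patches that carry enough mass and have small residual moments:
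\begin{equation}\label{eqEstimator}
 \widehat M:=\Big\{p\;\Big|\;\tau=(p,O,P)\in\T,\ \ \widehat\theta_{\tau,*}\ge2\kappa_0,\ \ \max_{|\alpha|\le\ell}|\widehat\theta_{\tau,\alpha}|\le C_0h^s\Big\}.
\end{equation}
The constants $\kappa_0$ and $C_0$ are chosen in the proof.

In one regime, specified below, the errors are Gaussian and we use a variant of $\widehat\theta_{\tau,a}$. For a multi-index $\nu$ let $H_\nu(y):=\E[(y+i\sigma\eps_1)^\nu]$. Then $\widehat m_\nu:=n^{-1}\sum_jH_\nu(Y_j)$ is unbiased for $m_\nu:=\int x^\nu\dd G$, and the variant is
\begin{equation}\label{eqMoment}
 \widehat\theta_{\tau,a}:=\frac1{h^d}\sum_{|\nu|\le\lceil e^2/h\rceil}\frac{\partial^\nu\zeta_{\tau,a}(0)}{\nu!}\,\widehat m_\nu.
\end{equation}

\subsection{Statement of the theorem}

\begin{assumption}\label{assG}
The probability measure $G$ and its support $M$ satisfy the following.
\begin{enumerate}[(i)]
\item For each $p\in M\cap B(0,2)$ there are an orthogonal matrix $O$ and a map $f:\{u\in\R^d:|u|<r_0\}\to\R^q$ with $f(0)=0$, $f'(0)=0$ and $\|f\|_{C^s}\le L$ such that
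\[
 M\cap B(p,r_0)=\{p+O(u,f(u)):|u|<r_0\}\cap B(p,r_0).
\]
\item $G(B(p,r))\ge r^d/L$ for $p\in M\cap B(0,2)$ and $r\le r_0$, and $G(B(x,r))\le Lr^d$ for all $x\in\R^D$ and $r>0$.
\end{enumerate}
\end{assumption}

The H\"older norm is defined in the Appendix. Let $\G$ be the class of these measures, and let $\G_b$ be the subclass with $M\subset\B$. For $s=2$, condition (i) holds if $M$ has no boundary and its reach is bounded below. Condition (ii) then holds if the density of $G$ on $M$ is bounded above, and bounded below on $M\cap B(0,3)$. Our loss is the Hausdorff distance in the window $\B$,
\[
 H(M',M):=\min\Big\{2,\ \sup_{x\in M'\cap\B}\dist(x,M)\vee\sup_{x\in M\cap\B}\dist(x,M')\Big\},
\]
with $\sup\emptyset=0$ and $\dist(x,\emptyset)=\infty$. For nonempty subsets of $\B$ this is the usual Hausdorff distance.

\begin{assumption}\label{assEps}
The errors are either standard Gaussian or ordinary smooth. By the latter we mean that there are $\beta>q\vee(1+q/2)$, $b\in[0,d)$ and $0<\lambda/2<\kappa<\lambda'$ such that
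\begin{enumerate}[(i)]
\item $e^{-\lambda|x|}\lesssim f_\eps(x)\lesssim|x|^{-b}e^{-\lambda'|x|}$ for $x\neq0$,
\item $|\varphi_\eps(\xi)|\gtrsim\jb\xi^{-\beta}$ and $|\varphi_\eps(\xi+i\eta)|\lesssim\jb\xi^{-\beta}$ for $\xi,\eta\in\R^D$ with $|\eta|\le\kappa$.
\end{enumerate}
In the ordinary smooth case we set $\gamma:=2\beta-q-2>0$.
\end{assumption}

To describe the rates, put
\[
 \rho:=\frac{\log n}n,\qquad N:=\frac{\sigma^{2s+d-2}}{\rho},\qquad\Lambda:=\log(e+N)
\]
and
\begin{equation}\label{eqRate}
 h_n:=\begin{cases}
 \rho^{1/d}\vee(\sigma^2\rho)^{1/(2s+d)},&N\le1,\\[2pt]
 \sigma N^{-1/(2s+d+\gamma)},&N>1,\text{ ordinary smooth errors},\\[2pt]
 \sigma\Lambda^{-1/2},&N>1,\text{ Gaussian errors, class }\G,\\[2pt]
 \Lambda^{-1}\log(1+\sigma\Lambda^{1/2}),&N>1,\text{ Gaussian errors, class }\G_b.
 \end{cases}
\end{equation}
Uniformly in $\sigma\in[0,1]$ we have $h_n\gtrsim n^{-C}$ and $h_n\to0$. In the last two lines the convergence holds because either $\sigma^{2s+d-2}\le n^{-1/2}$ or $\Lambda\gtrsim\log n$. The part of the last line in which $\sigma^2\Lambda>1$ is called the \emph{moment regime}. There we use \eqref{eqMoment}, and everywhere else \eqref{eqTheta}.

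\begin{theorem}\label{thmUpper}
Let Assumption~\ref{assEps} hold and let $\mathcal C$ be one of the classes $\G$ and $\G_b$. There are constants $\kappa_0,C_0,A,C,n_0$ such that the estimator \eqref{eqEstimator} with $h=Ah_n$ satisfies
\[
 \sup_{G\in\mathcal C}\E\big[H(\widehat M,M)\big]\le Ch_n^s
 \qquad\text{for all }n\ge n_0\text{ and }\sigma\in[0,1].
\]
\end{theorem}

The rates in the following examples are exact by Theorem~\ref{thmLower} below.

\begin{example}
For Gaussian errors and $\sigma=1$ the rate is $(\log n)^{-s/2}$ over $\G$ and $(\log\log n/\log n)^s$ over $\G_b$. With $s=2$ the first rate meets the lower bound of \cite{GPVW}. The second does not contradict that bound, which is proved with unbounded manifolds.
\end{example}

\begin{example}
Let the errors be Gaussian and let $\sigma\to0$. An accuracy of order $\sigma^s$ is reached when $N\sim1$, that is, with
\[
 n\sim\sigma^{-(2s+d-2)}\log(1/\sigma)
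\]
observations. For $s=2$, the accuracy $\sigma^2$ of \cite{FILN} thus costs $\sigma^{-d-2}\log(1/\sigma)$ observations. Any larger sample of size polynomial in $1/\sigma$ gains at most a factor $\log(1/\sigma)$. For $s>2$, polynomial sample sizes suffice to improve on $\sigma^2$ by a power of $\sigma$.
\end{example}

\begin{example}
Let $\varphi_\eps(\xi)=(1+|\xi|^2)^{-\beta/2}$ with $\beta>q\vee(1+q/2)$. The density is a Bessel kernel \cite{ArS}. It is positive and radially decreasing, behaves like a power of $|x|$ times $e^{-|x|}$ at infinity, and is $O(|x|^{-b})$ at zero for every $b>(D-\beta)\vee0$. Hence Assumption~\ref{assEps} holds with $(\lambda,\kappa,\lambda')=(1.1,0.6,0.9)$. For $\sigma=1$ the rate is
\[
 (\log n/n)^{s/(2s+2\beta+2d-D-2)}.
\]
In particular, hypersurfaces with multivariate Laplace errors ($\beta=2$) have the rate $(\log n/n)^{s/(2s+d+1)}$.
\end{example}

\subsection{Discussion}

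The estimator of \cite{GPVW} is a level set of a deconvolution density estimator. Such a set is about as thick as the bandwidth, which explains the order $(\log n)^{-1/2}$. In \eqref{eqEstimator} the mass condition plays the same role and locates $M$ to order $h$. The residual moments improve this to $h^s$ without using higher frequencies. They are small for a correct patch because the residual is small at every nearby point of $M$. No cancellation is involved, so the density of $G$ may be rough.

It matters that the test functions are linear in the residual. Heuristically, for $\sigma\le h$ a local mean of residuals fluctuates by $\sigma(nh^d)^{-1/2}$. A threshold on the local mean of their squares would only detect a displacement of order $\sigma(nh^d)^{-1/4}$.

For ordinary smooth errors the rate is that of a $d$-dimensional inverse problem with degree of ill-posedness $\gamma/2=\beta-1-q/2$. The reduction from $\beta$ reflects the singularity of $G$. To first order, displacing $M$ adds a normal derivative of a point mass in $\R^q$, and this distribution has critical Sobolev index $-1-q/2$.

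The set $\widehat M$ is finite, and its construction requires polynomially many statistics in $n$. Over $\G_b$ it can be replaced by a nearly closest manifold from the class, which changes the risk bound only by a constant factor. We have not addressed adaptation to $s$ and $\sigma$, nor ordinary smooth errors with $\beta\le q\vee(1+q/2)$. Unlike \cite{FILN}, we do not track the dependence of the constants on $D$.

\section{Optimality}\label{secOpt}

No estimator improves on Theorem~\ref{thmUpper} in any regime. We only have to make sure that the classes are not degenerate.

\begin{theorem}\label{thmLower}
Let Assumption~\ref{assEps} hold and let $\mathcal C$ be one of the classes $\G$ and $\G_b$. Suppose that $r_0$ is sufficiently small and $L$ sufficiently large, depending only on $d,D,s$. There are constants $c>0$ and $n_0$ such that
\[
 \inf_{\widetilde M}\sup_{G\in\mathcal C}\E\big[H(\widetilde M,M)\big]\ge c\,h_n^s
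 \qquad\text{for all }n\ge n_0\text{ and }\sigma\in[0,1],
\]
where the infimum is over all estimators based on $Y_1,\dots,Y_n$.
\end{theorem}

The law of the observations depends nonlinearly on $M$. If a flat piece is replaced by the graph of an oscillating function $f$, then $f^2$ has low frequencies, and these survive the convolution. Following \cite{GPVW}, we therefore compare the graphs of $f$ and $-f$, so that only odd powers enter. To obtain sharp bounds for all $\sigma$, the oscillation has to be localized while all its odd powers keep oscillating. We achieve this with Thue--Morse signs for ordinary smooth errors and with slowly varying envelopes for Gaussian errors. The factor $\log\log n$ for $\G_b$ comes from a rippled sphere with a rotational symmetry of high order.

\section{Proof of the upper bound}\label{secProofUpper}

Until the last step of this section, constants do not depend on $A$. Summing the upper bound in Assumption~\ref{assG}(ii) over dyadic shells gives, for $z=(x-p)/h$ and all $p\in\R^D$,
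\begin{equation}\label{eqShell}
 h^{-d}\int_{|z|\ge K}\jb z^{-d-1}\,G(\mathrm dx)\lesssim\jb K^{-1},\qquad K\ge0.
\end{equation}
Both kinds of errors satisfy the upper bound in Assumption~\ref{assEps}(i) with some $b<d$. The same summation therefore shows that, for $\sigma>0$, the density of the observations satisfies
\begin{equation}\label{eqFY}
 f_Y(y)=\sigma^{-D}\int f_\eps\big((y-x)/\sigma\big)\,G(\mathrm dx)\lesssim\sigma^{-q}.
\end{equation}

The function $r_\tau(p+hz)/h$ is a polynomial in $z$ of degree at most $\ell$ with bounded coefficients. Hence $\zeta_{\tau,*}$ and the components of $\zeta_{\tau,\alpha}/h$ have the form
\begin{equation}\label{eqForm}
 \zeta(x)=\Psi\big((x-p)/h\big),\qquad\Psi=wQ,
\end{equation}
where $Q$ is a polynomial of degree at most $2\ell$ with coefficients bounded by a constant. These $\Psi$ are bounded in every Schwartz seminorm, and $\F\Psi$ is supported in $\B$. We begin with the action of the deconvolution operator on such functions. Let $(X,\eps,Y)$ stand for $(X_1,\eps_1,Y_1)$.

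\begin{lemma}\label{lemOperator}
Let $\zeta$ be as in \eqref{eqForm} and $g:=\F^{-1}[\F\zeta/\varphi_\eps(-\sigma\,\cdot)]$. Then $\E[g(Y)\mid X]=\zeta(X)$. Moreover:
\begin{enumerate}[(i)]
\item If $\sigma\le h$ and $Z:=(X-p)/h$, then
\[
 |g(Y)-\zeta(X)|\lesssim\frac\sigma h\,\jb\eps\min\big\{1,\jb\eps^{d+1}\jb Z^{-d-1}\big\}.
\]
\item If $\sigma>h$, then $\|g\|_\infty\lesssim\omega$ and $\E[g(Y)^2]\lesssim\sigma^{-q}h^D\omega^2$. Here $\omega:=\exp(\sigma^2/(2h^2))$ for Gaussian errors and $\omega:=(\sigma/h)^\beta$ for ordinary smooth errors.
\end{enumerate}
\end{lemma}

\begin{proof}
Fourier inversion and Fubini's theorem give the identity. We have $g(y)=\widetilde\Psi((y-p)/h)$ with $\F\widetilde\Psi(\xi)=\F\Psi(\xi)/\varphi_\eps(-\sigma\xi/h)$.

(i) The function $\varphi_\eps$ is smooth, has no real zeros and equals one at the origin. Thus the multiplier $1/\varphi_\eps(-\sigma\xi/h)-1$ and each of its derivatives are $O(\sigma/h)$ on $\B$. It follows that $|\widetilde\Psi(z)-\Psi(z)|\lesssim(\sigma/h)\jb z^{-d-1}$. The mean value theorem for $\Psi$ now yields
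\[
 |\widetilde\Psi(Z+\sigma\eps/h)-\Psi(Z)|\lesssim\frac\sigma h\,\jb\eps\sup_{0\le t\le1}\jb{Z+t\eps}^{-d-1}.
\]
The claim follows from $\jb Z\lesssim\jb\eps\jb{Z+t\eps}$.

(ii) We have $|\F\widetilde\Psi|\lesssim\omega\mathbf 1_\B$. Hence $\|g\|_\infty\lesssim\omega$ and, by Plancherel's identity, $\|g\|_{L^2}^2\lesssim h^D\omega^2$. Now apply \eqref{eqFY}.
\end{proof}

\subsection{The bias}

We first show that the exact functionals determine $M$ to order $h^s$. The fit of a patch is measured by
\[
 S_\tau:=\sup_{x\in M}|r_\tau(x)|\,\jb{(x-p)/h}^{-s},
\]
which is finite since $\ell<s$.

\begin{lemma}\label{lemBias}
There are $\kappa_0,C_1,h_0>0$ such that the following holds for $h\le h_0$ and $G\in\G$.
\begin{enumerate}[(i)]
\item For each $p_0\in M\cap\B$ there is $\tau=(p,O,P)\in\T$ with
\[
 |p-p_0|\le h^s,\qquad\theta_{\tau,*}\ge3\kappa_0,\qquad S_\tau+\max_\alpha|\theta_{\tau,\alpha}|\le C_1h^s.
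\]
\item Every patch $\tau=(p,O,P)$ with $\theta_{\tau,*}\ge\kappa_0$ satisfies
\[
 \dist(p,M)+S_\tau\le C_1\big(h^s+\max_\alpha|\theta_{\tau,\alpha}|\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(O_0,f)$ describe $M$ near $p_0$ as in Assumption~\ref{assG}(i). Let $P_0$ be the Taylor polynomial of $f$ of degree $\ell$ at zero, and put $\tau_0:=(p_0,O_0,P_0)$. Then $|r_{\tau_0}(x)|\lesssim|x-p_0|^s$ for all $x\in M$. For $|x-p_0|<r_0$ this is Taylor's theorem, and otherwise it holds because $r_{\tau_0}$ has degree at most $\ell$.

Choose $\tau\in\T$ within $h^s$ of $\tau_0$. Then $|r_\tau(x)-r_{\tau_0}(x)|\lesssim h^s\jb{x-p_0}^\ell$ and $|x-p_0|\lesssim h\jb z$. Thus $S_\tau\lesssim h^s$, and \eqref{eqShell} gives $|\theta_{\tau,\alpha}|\lesssim S_\tau$. Finally,
\[
 \theta_{\tau,*}\ge h^{-d}G(B(p_0,h))\min_{|z|\le2}w(z)\ge L^{-1}\min_{|z|\le2}w(z)=:3\kappa_0.
\]

(ii) \textbf{Step 1: Localization.} By \eqref{eqShell} there is a constant $K$ such that $\theta_{\tau,*}\ge\kappa_0$ implies $|p-p_0|\le Kh$ for some $p_0\in M$. For small $h$ the point $p_0$ lies in $B(0,3/2)$. Let $\Gamma(u):=p_0+O_0(u,f(u))$ be the parametrization of $M$ near $p_0$. The $C^s$-norm of $r_\tau\circ\Gamma$ is bounded by a constant.

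Let $R$ be the Taylor polynomial of degree $\ell$ of $t\mapsto r_\tau(\Gamma(ht))$ at zero, and put $\|R\|:=\max_{|t|\le1}|R(t)|$. Let $t(x)\in\R^d$ consist of the first $d$ coordinates of $O_0^\top(x-p_0)/h$. Then
\begin{equation}\label{eqTaylor}
 |r_\tau(x)-R(t(x))|\lesssim|x-p_0|^s\lesssim h^s\jb z^s,\qquad x\in M.
\end{equation}
Indeed, for $|x-p_0|<r_0$ we have $x=\Gamma(ht(x))$ and Taylor's theorem applies. For the other $x$ we use that both terms are polynomials in $x-p_0$ of degree at most $\ell$ with bounded coefficients. In particular, $S_\tau\lesssim\|R\|+h^s$.

\textbf{Step 2: The moments control $R$.} Choose $|t_0|\le1$ with $|R(t_0)|=\|R\|$. By equivalence of norms on polynomials there is a constant $c_1\in(0,1)$ such that $|R(t)|\ge\|R\|/2$ for $|t-t_0|\le c_1$. The ball $B(\Gamma(ht_0),c_1h)$ has mass at least $(c_1h)^d/L$. On this ball $|t(x)-t_0|\le c_1$ and $|z|\le K+3$. Since $w>0$, we obtain
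\[
 \|R\|^2\lesssim h^{-d}\int w(z)|R(t(x))|^2\,G(\mathrm dx).
\]
Now $t(x)$ is an affine function of $z$ with bounded coefficients. So $R(t(x))=\sum_{|\alpha|\le\ell}b_\alpha z^\alpha$ with $b_\alpha\in\R^q$ and $|b_\alpha|\lesssim\|R\|$. Replacing one factor $R(t(x))$ by $r_\tau(x)$ and using \eqref{eqTaylor} and \eqref{eqShell}, we find
\[
 \|R\|^2\lesssim\Big|\sum_\alpha b_\alpha\cdot\theta_{\tau,\alpha}\Big|+\|R\|h^s.
\]
With $\Delta:=h^s+\max_\alpha|\theta_{\tau,\alpha}|$ this gives $\|R\|\lesssim\Delta$, and hence $S_\tau\lesssim\Delta$.

\textbf{Step 3: The distance from $p$ to $M$.} Let $c_2>0$ be a small constant. If $\Delta\ge c_2h$, then $\dist(p,M)\le Kh\lesssim\Delta$. Suppose that $\Delta<c_2h$, and write $O^\top O_0(t,0)=(T_1t,T_2t)\in\R^d\times\R^q$.

Since $P'(0)=0$ and $|p-p_0|\le Kh$, the derivative of $R$ at zero is $h(T_2+O(h))$. Therefore $\|T_2\|\lesssim c_2+h$, which is at most $1/2$ if $c_2$ and $h_0$ are small. From $|T_1t|^2+|T_2t|^2=|t|^2$ we see that $T_1$ is invertible with $\|T_1^{-1}\|\le2$.

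The first $d$ coordinates of $O^\top(\Gamma(ht)-p)/h$ equal $T_1t+\vartheta(t)$ with a continuous $\vartheta$. For $|t|\le2K+2$ and small $h$ we have $|\vartheta(t)|\le K+|f(ht)|/h\le K+1$. By Brouwer's theorem, $-T_1^{-1}\vartheta$ has a fixed point $t_*$ with $|t_*|\le2K+2$. For $x_*:=\Gamma(ht_*)\in M$ the first $d$ coordinates of $O^\top(x_*-p)$ vanish, so $|x_*-p|=|r_\tau(x_*)|$. Since also $|x_*-p|\lesssim h$, we conclude that $|x_*-p|\lesssim S_\tau\lesssim\Delta$.
\end{proof}

\subsection{The stochastic error}

\begin{proposition}\label{propStoch}
For every $\epsilon\in(0,1]$ there are $A$ and $n_0$ with the following property. If $h=Ah_n$, $n\ge n_0$, $\sigma\in[0,1]$ and $G\in\mathcal C$, then with probability at least $1-h^s$ all $\tau\in\T$ satisfy
\begin{equation}\label{eqGood}
 |\widehat\theta_{\tau,*}-\theta_{\tau,*}|\le\epsilon,\qquad
 \max_\alpha|\widehat\theta_{\tau,\alpha}-\theta_{\tau,\alpha}|\le\epsilon(h^s+S_\tau).
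\end{equation}
\end{proposition}

\begin{proof}
We take $A\ge20$. In the first two cases below we are outside the moment regime. There we apply Bernstein's inequality \eqref{eqBernstein} with $t=C\log n$ to each statistic. Since $|\T|\lesssim n^C$ and $h\gtrsim n^{-C}$, a union bound gives the required probability. If $N>1$, we shall use that
\begin{equation}\label{eqRatio}
 \sigma/h\le2\Lambda^{1/2}/A\quad\text{(Gaussian)},\qquad
 \sigma/h=N^{1/(2s+d+\gamma)}/A\quad\text{(ordinary smooth)},
\end{equation}
and that $e^\Lambda\le4N$.

\textbf{Case 1: $\sigma\le h$.} Let $\zeta$ be a component of $\zeta_{\tau,\alpha}$ and $g$ its deconvolution. We have $|\zeta(X)|\lesssim S_\tau\jb Z^{-d-1}$. Applying Lemma~\ref{lemOperator}(i) to $\zeta/h$ gives
\[
 |g(Y)|\lesssim(\sigma+S_\tau)\jb\eps\min\big\{1,\jb\eps^{d+1}\jb Z^{-d-1}\big\}.
\]
The error $\eps$ has an exponential moment and is independent of $Z$. Hence, by \eqref{eqShell}, for $k\ge2$,
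\[
 \E|g(Y)|^k\le C^k(\sigma+S_\tau)^k\,\E\jb\eps^{k+d+1}\,\E\jb Z^{-d-1}\le k!\,C^k(\sigma+S_\tau)^kh^d.
\]
For $\zeta_{\tau,*}$ the same bound holds with $1$ in place of $\sigma+S_\tau$. With $U:=\rho h^{-d}$, Bernstein's inequality yields
\[
 |\widehat\theta_{\tau,*}-\theta_{\tau,*}|\lesssim\sqrt U+U,\qquad
 |\widehat\theta_{\tau,\alpha}-\theta_{\tau,\alpha}|\lesssim(\sigma+S_\tau)(\sqrt U+U).
\]
It thus suffices to show that $U$ and $V:=\sigma^2Uh^{-2s}$ are $O(1/A)$. For $N\le1$ this is immediate from \eqref{eqRate}. For $N>1$ it follows from \eqref{eqRatio}, because $U\le N^{-1}(\sigma/h)^d$ and $V=N^{-1}(\sigma/h)^{2s+d}$.

\textbf{Case 2: $\sigma>h$.} Here $N>1$, since $N\le1$ implies $h_n\ge\sigma$. Put
\[
 V:=N^{-1}(\sigma/h)^{2s+d-2-q}\omega^2.
\]
For ordinary smooth errors \eqref{eqRatio} gives $V=A^{-(2s+d+\gamma)}$. For Gaussian errors it gives $V\le N^{-1}(2\Lambda^{1/2}/A)^{2s+d}e^{\Lambda/2}$. In both cases $V\lesssim1/A$. By Lemma~\ref{lemOperator}(ii) and Bernstein's inequality,
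\begin{align*}
 h|\widehat\theta_{\tau,*}-\theta_{\tau,*}|+|\widehat\theta_{\tau,\alpha}-\theta_{\tau,\alpha}|
 &\lesssim h^{1-d}\big((\rho\sigma^{-q}h^D)^{1/2}\omega+\rho\omega\big)\\
 &=h^s\sqrt V+h^{2s-1}V\,(\sigma/h)^q/\omega.
\end{align*}
We have $(\sigma/h)^q\lesssim\omega$, where $\beta>q$ is used in the ordinary smooth case. As $s>1$, the bound is $O(h^sA^{-1/2})$, and \eqref{eqGood} follows for large $A$.

\textbf{Case 3: The moment regime.} Now $\sigma^2>1/\Lambda\ge1/\log(e+n)$, so that $\Lambda/\log n\to1$. Let $k:=1/h$ and $J:=\lceil e^2k\rceil$. Since $k\le\Lambda/(A\log2)$, we have $J\le\Lambda$ for large $n$.

The Fourier transform of each test function $\zeta$ is supported in $k\B$ and has bounded $L^1$-norm. Thus every derivative of $\zeta$ of order $j$ along unit vectors is $O(k^j)$, with a constant independent of $j$. On $\B\supset M$, the Taylor polynomial of degree $J$ therefore approximates $\zeta$ up to a multiple of $k^{J+1}/(J+1)!\le e^{-J}$. Simultaneously for all $\tau$ and $a$ we get
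\[
 h^d|\widehat\theta_{\tau,a}-\theta_{\tau,a}|\lesssim e^{-J}+W,\qquad
 W:=\sum_{|\nu|\le J}\frac{k^{|\nu|}}{\nu!}|\widehat m_\nu-m_\nu|.
\]
For $|\nu|\le J$, Jensen's inequality and the moments of the normal law give
\[
 \E[H_\nu(Y)^2]\le\E\big[(1+\sigma|\eps_1|+\sigma|\eps_2|)^{2J}\big]\le\big(C(1+\sigma\sqrt J)\big)^{2J}.
\]
Consequently,
\[
 \E W\le n^{-1/2}e^{Dk}\big(C(1+\sigma\sqrt\Lambda)\big)^J
 \le n^{-1/2}\exp\big(Ck\log(1+\sigma\sqrt\Lambda)\big)=n^{-1/2}e^{C\Lambda/A}.
\]
For large $A$ this is at most $n^{-2/5}$. Hence $W\le n^{-1/5}$ with probability at least $1-n^{-1/5}$. Both $e^{-J}$ and $n^{-1/5}$ are $o(h^{s+d})$, since $h\to0$ and $h\gtrsim1/\log n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmUpper}}

Take $\kappa_0$ and $C_1$ from Lemma~\ref{lemBias}. Put $C_0:=C_1+1$ and $\epsilon:=\min\{1,\kappa_0,1/C_1\}$, and choose $A$ according to Proposition~\ref{propStoch}. Suppose that \eqref{eqGood} holds.

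The patches from Lemma~\ref{lemBias}(i) then meet both conditions in \eqref{eqEstimator}. So every point of $M\cap\B$ lies within $h^s$ of $\widehat M$. Conversely, a patch that meets these conditions has $\theta_{\tau,*}\ge\kappa_0$, and Lemma~\ref{lemBias}(ii) gives
\[
 \dist(p,M)+S_\tau\le C_1\big((C_0+2)h^s+\epsilon S_\tau\big)\le C_1(C_0+2)h^s+S_\tau.
\]
We cancel $S_\tau$ and obtain $H(\widehat M,M)\lesssim h^s$. The event on which \eqref{eqGood} fails contributes at most $2h^s$ to the risk. \qed

\section{Proof of the lower bound}\label{secProofLower}

All manifolds in this section lie in $\R^{d+1}\subset\R^D$, whose points we write as $(u,v)$ with $u\in\R^d$ and $v\in\R$. The letter $A$ again denotes a large constant, and the constants in the bounds on divergences do not depend on it. We call two manifolds \emph{$\delta$-separated} if one of them has a point in $B(0,3/4)$ at distance at least $\delta$ from the other. For $\delta<1/4$, no set has loss less than $\delta/2$ with respect to both.

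Fix a smooth compact $d$-manifold $M_*\subset B(0,3/4)\cap\R^{d+1}$ without boundary such that $M_*\cap B(0,1/4)=\{(u,0):|u|<1/4\}$. Let $G_*$ be the uniform law on $M_*$. For a function $f$ supported in $\{|u|\le1/8\}$, let $G_f$ be the image of $G_*$ under the map that sends the points $(u,0)$ of the flat piece to $(u,f(u))$ and fixes the rest of $M_*$.

Suppose that $\|f\|_{C^s}\le1$ and that $\|f\|_{C^1}$ is small. Then Assumption~\ref{assG}(i) holds with fixed $r_0$ and $L$ by the inverse function theorem, and (ii) holds because the map is uniformly bi-Lipschitz. Thus $G_f\in\G_b$. The same argument applies to graphs over a sphere or a plane, which we use in Section~\ref{secGlobal}.

In the next three subsections, $f_1,\dots,f_J$ are smooth functions with disjoint supports in $\{|u|\le1/8\}$. Each attains the value $\delta:=c_0h^s$, and its derivatives of order $k\le\ell+1$ are $O(\delta h^{-k})$. If the constant $c_0\in(0,1]$ is small and $n$ is large, then all sums $f=\sum_j\pm f_j$ satisfy the conditions above. Different choices of signs give $\delta$-separated manifolds.

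Let $G_0$ correspond to positive signs throughout, and let $G_j$ be obtained from it by reversing the $j$th sign. Denote by $Q_j$ the resulting law of one observation. By \eqref{eqFano}, the minimax risk is at least a multiple of $\delta$ as soon as
\begin{equation}\label{eqGoal}
 \log J\gtrsim\log n\qquad\text{and}\qquad\max_j\KL(Q_j,Q_0)\lesssim\rho/A
\end{equation}
with $A$ large enough.

\subsection{The noiseless term}

Let $N\le1$ and $h_n=\rho^{1/d}$; compare \cite{KZ}. Take $h:=h_n/A$ and $f_j:=\delta\psi((\cdot-u_j)/h)$, where $\psi$ is a fixed bump function with $\psi(0)=1$ and there are $J\sim h^{-d}$ centres $u_j$. Draw the signs independently and uniformly, and generate the $X_i$ as images of a sample from $G_*$.

Each support has the same $G_*$-mass $\pi_0\lesssim\rho/A^d$. The number of supports that the sample misses has mean $J(1-\pi_0)^n$. For large $A$ this is at least $Jn^{-1/2}$, which tends to infinity. The events of being missed are negatively correlated, so the variance is at most the mean. Hence, with probability tending to one, some support is missed.

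The observations do not depend on the sign attached to the first such support. Conditionally on everything else, any estimator therefore has loss at least $\delta/2$ with probability at least $1/2$.

\subsection{The polynomial rates}

Assume that either $N\le1$ and $h_n=(\sigma^2\rho)^{1/(2s+d)}\ge\rho^{1/d}$, or $N>1$ and the errors are ordinary smooth. In both cases $h_n^s\le\sigma$ and $\log(1/h_n)\gtrsim\log n$. Let $h:=h_n/A$, and let $f_j$ and $J\sim h^{-d}$ be as before. For Gaussian errors, convexity of the Kullback--Leibler divergence gives
\[
 \KL(Q_j,Q_0)\lesssim\sigma^{-2}\|f_j\|_{L^2}^2\lesssim\sigma^{-2}h^{2s+d},
\]
and \eqref{eqGoal} follows. For ordinary smooth errors we shall choose $\psi$ such that
\begin{equation}\label{eqChi}
 \KL(Q_j,Q_0)\le\chi^2(Q_j,Q_0)\lesssim\sigma^{-2}h^{2s+d}\,(1\wedge h/\sigma)^\gamma.
\end{equation}
By \eqref{eqRate} this also implies \eqref{eqGoal}.

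Fix an integer $m\ge\beta$ and a smooth $\psi_0$ supported in $\{|u|\le1/4\}$ with $0\le\psi_0\le1=\psi_0(0)$. Let $\Theta_t$ denote translation by $te_1$, and put
\[
 \psi:=\prod_{k=0}^{m-1}(\mathrm{Id}-\Theta_{2^k})\psi_0.
\]
This is a sum of $2^m$ translates of $\pm\psi_0$ with disjoint supports.

\textbf{Step 1: Rescaling.} We divide all coordinates by $\sigma$, which does not change $\chi^2$. The bump $f_j$ becomes a translate $f$ of $(\delta/\sigma)\psi(\cdot/t)$, where $t:=h/\sigma$. It satisfies $|f|\le1$ and $\sigma^d\|f\|_{L^2}^2\lesssim\sigma^{-2}h^{2s+d}$. Define the signed measure $\mu_f$ by
\[
 \int\phi\dd\mu_f:=\int\big(\phi(u,f(u))-\phi(u,-f(u))\big)\dd u.
\]
The map $f\mapsto\mu_f$ is odd, and it is additive over disjoint supports.

The rescaled densities of $Q_j$ and $Q_0$ differ by a constant multiple of $\sigma^d\mu_f*f_\eps$. Let $x=(u,0)$ with $u$ in the support of $f$. The rescaled $G_0$ gives mass at least a multiple of $\sigma^d$ to $B(x,2)$. By Assumption~\ref{assEps}(i), the rescaled density of $Q_0$ at $y$ is thus at least a multiple of $\sigma^de^{-\lambda|y-x|}$. Taking the infimum over these $x$, we get
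\begin{equation}\label{eqChi2}
 \chi^2(Q_j,Q_0)\lesssim\sigma^d\int(\mu_f*f_\eps)(y)^2\,\inf_xe^{\lambda|y-x|}\dd y.
\end{equation}

\textbf{Step 2: A weighted estimate.} Let $g:\R^d\to[-1,1]$ be measurable and supported in a ball of constant radius about zero. Fix $\lambda_1\in(\lambda,2\kappa)$. There is a finite set of vectors $\eta$ of length $\kappa$ such that $e^{\lambda_1|y|}\le\sum_\eta e^{-2\eta\cdot y}$. Plancherel's identity and Assumption~\ref{assEps}(ii) give
\begin{equation}\label{eqWeighted}
 I(g):=\int(\mu_g*f_\eps)(y)^2e^{\lambda_1|y|}\dd y\lesssim\sum_\eta\int|\F\mu_g(\xi+i\eta)|^2\jb\xi^{-2\beta}\dd\xi.
\end{equation}
Write $\xi=(\xi',\xi'')\in\R^d\times\R^q$, and likewise for $\eta$. As a function of $\xi'$, $\F\mu_g(\xi+i\eta)$ is the Fourier transform of $2ie^{-\eta'\cdot u}\sin((\xi_{d+1}+i\eta_{d+1})g(u))$. Therefore
\begin{equation}\label{eqSlice}
 \int|\F\mu_g(\xi+i\eta)|^2\dd\xi'\lesssim\jb{\xi''}^2\|g\|_{L^2}^2.
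\end{equation}
Since $2\beta-2>q$, it follows that $I(g)\lesssim\|g\|_{L^2}^2$.

\textbf{Step 3: The case $t>1$.} Split $f=\sum_kg_k$ along the unit lattice cubes that meet its support. In each of these cubes choose a point $x_k=(u,0)$ with $u$ in the support of $f$. The sum $\sum_ke^{-(\lambda_1-\lambda)|y-x_k|}$ is bounded uniformly in $y$. By the Cauchy--Schwarz inequality, the integrand in \eqref{eqChi2} is thus at most a multiple of $\sum_k(\mu_{g_k}*f_\eps)(y)^2e^{\lambda_1|y-x_k|}$. Step~2 yields $\chi^2(Q_j,Q_0)\lesssim\sigma^d\|f\|_{L^2}^2$, which is \eqref{eqChi}.

\textbf{Step 4: The case $t\le1$.} After a translation, $\mu_f=\prod_{k<m}(\mathrm{Id}-\Theta_{2^kt})\mu_g$ with $g:=(\delta/\sigma)\psi_0(\cdot/t)$. Hence
\[
 |\F\mu_f(\xi+i\eta)|\,\jb\xi^{-\beta}
 \lesssim|\F\mu_g(\xi+i\eta)|\,(1\wedge t\jb\xi)^m\jb\xi^{-\beta}
 \le|\F\mu_g(\xi+i\eta)|\,(t\wedge\jb{\xi''}^{-1})^\beta.
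\]
Applying \eqref{eqWeighted} to $f$ and \eqref{eqSlice} to $g$, we obtain
\[
 I(f)\lesssim\|g\|_{L^2}^2\int_{\R^q}\jb{\xi''}^2(t\wedge\jb{\xi''}^{-1})^{2\beta}\dd\xi''\lesssim\|f\|_{L^2}^2\,t^{2\beta-2-q}.
\]
Together with \eqref{eqChi2} this proves \eqref{eqChi}.

\subsection{Gaussian errors of small size}

Let $N>1$ and $\sigma^{2s+d-2}\le n^{-1/2}$. Then $h_n\sim\sigma\Lambda^{-1/2}$ for both classes. Put
\[
 m:=\lceil\Lambda\rceil+\ell,\qquad r:=\sigma\sqrt m,\qquad h:=\frac{\sigma}{A\sqrt m}.
\]
Let $E_1,\dots,E_J$ be translates of the cutoff function from \eqref{eqCutoff} with disjoint supports in $\{|u|\le1/8\}$. We can take $J\gtrsim(mr)^{-d}$, so $\log J\gtrsim\log n$. Since $h\le r$, the functions $f_j(u):=\delta E_j(u)\cos(u_1/h)$ have the required properties, and $\delta\le\sigma^s$.

Let $\phi_\sigma$ be the density of $\sigma\eps$ and $q_0$ the density of $Q_0$. We work in the Hilbert space $L^2(1/q_0)$ with norm $\|\cdot\|$. Let $x$ be in the support of $G_0$, and let $\bar x$ be the barycentre of $G_0$ on $B(x,\sigma)$. Jensen's inequality for the exponential function gives
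\[
 q_0\ge e^{-1/2}G_0(B(x,\sigma))\,\phi_\sigma(\cdot-\bar x)\gtrsim\sigma^d\phi_\sigma(\cdot-\bar x).
\]
For $z\in\mathbb C^D$ put $\Phi(z):=\phi_\sigma(\cdot-z)$. A Gaussian integral shows that
\begin{equation}\label{eqEntire}
 \|\Phi(z)\|^2\lesssim\sigma^{-d}\int\frac{|\phi_\sigma(y-z)|^2}{\phi_\sigma(y-\bar x)}\dd y=\sigma^{-d}\exp\big(|z-\bar x|^2/\sigma^2\big).
\end{equation}
In particular, $\Phi$ is an entire function with values in $L^2(1/q_0)$. Define
\[
 F(u,t):=\Phi\big(u,\delta E_j(u)\cos t\big)-\Phi\big(u,-\delta E_j(u)\cos t\big),\qquad I:=\int F(u,u_1/h)\dd u.
\]
Then $\chi^2(Q_j,Q_0)\lesssim\|I\|^2$.

Since $F(u,t+\pi)=-F(u,t)$, we have $\int F(u+k\pi he_1,u_1/h)\dd u=(-1)^kI$ for every integer $k$. The $m$th difference of $F$ in its first argument, with step $\pi he_1$, therefore integrates to $(-2)^mI$. This gives
\begin{equation}\label{eqDiff}
 \|I\|\le(\pi h/2)^m\int\sup_t\|\partial_{u_1}^mF(u,t)\|\dd u.
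\end{equation}

The integrand vanishes outside the support of $E_j$. Fix $u$ in this support. By \eqref{eqEntire}, $\|\Phi(u+ze_1,v)\|\le C^m\sigma^{-d/2}$ for complex numbers $z,v$ with $|z|\le r$ and $|v|\le3\sigma$. By the Schwarz lemma, the odd part in $v$ has norm at most $C^m\sigma^{-d/2}|v|/\sigma$.

The derivative in \eqref{eqDiff} does not change if $z\mapsto E_j(u+ze_1)$ is replaced by its Taylor polynomial of degree $m$. By \eqref{eqCutoff}, this polynomial is bounded by $e<3$ on the complex disc $|z|\le r$. Cauchy's inequality now yields
\[
 \|\partial_{u_1}^mF(u,t)\|\le m!\,r^{-m}C^m\sigma^{-d/2}\,\delta/\sigma.
\]
The support of $E_j$ has volume at most $C(mr)^d\le C^m\sigma^d$, and $hm/r=1/A$. Hence $\|I\|\le(C/A)^m\sigma^{s-1+d/2}$. Since $N\le e^m$, we conclude for large $A$ that
\[
 \KL(Q_j,Q_0)\le\chi^2(Q_j,Q_0)\lesssim(C/A)^{2m}N\rho\lesssim\rho/A,
\]
which is \eqref{eqGoal}.

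\subsection{Gaussian errors of large size}\label{secGlobal}

It remains to treat $\sigma^{2s+d-2}>n^{-1/2}$. Here $\Lambda\gtrsim\log n$, and two hypotheses suffice. Write $h_n=\eta/\Lambda$, where $\eta:=\sigma\sqrt\Lambda$ for $\G$ and $\eta:=\log(1+\sigma\sqrt\Lambda)$ for $\G_b$. Let $k:=\lceil A/h_n\rceil$ and $\delta:=c_0k^{-s}$.

We construct laws $G^t$, $t\in\R$, in the respective class. They are periodic in $t$ with period $2\pi/k$, and the supports of $G^0$ and $G^{\pi/k}$ are $\delta$-separated. Moreover, $F(t):=G^t*\phi_\sigma$ extends to an entire function with values in $L^1(\R^D)$ such that
\begin{equation}\label{eqStrip}
 \|F(t)\|_{L^1}\le e^\Lambda\qquad\text{for }|\operatorname{Im}t|\le\eta.
\end{equation}
To verify \eqref{eqStrip} we use $\|\phi_\sigma(\cdot-z)\|_{L^1}=\exp(|\operatorname{Im}z|^2/(2\sigma^2))$.

For $\G$ we take cosine graphs as in \cite{GPVW}. Let $U$ have the standard normal density $\phi$ on $\R^d$, and let $G^t$ be the law of $(U,\delta\cos(k(U_1-t)))$. A change of variables gives
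\[
 F(t)=\int\phi(u+te_1)\,\phi_\sigma\big(\cdot-(u+te_1,\delta\cos(ku_1))\big)\dd u.
\]
This is entire in $t$. On the strip its norm is at most $\exp(\eta^2/2+\eta^2/(2\sigma^2))\le e^\Lambda$.

For $\G_b$ let $W$ be uniform on the unit sphere of $\R^{d+1}$, and let $G^t$ be the law of
\[
 \Big(\tfrac12+\delta\operatorname{Re}\big[e^{-ikt}(W_1+iW_2)^k\big]\Big)W.
\]
On the sphere, the derivatives of $(x_1+ix_2)^k$ of order $j\le\ell+1$ are $O(k^j)$. So $G^t\in\G_b$ if $c_0$ is small, and the separation is attained in the direction $e_1$. Let $R_t$ be the rotation by the angle $t$ in the first two coordinates. Then $G^t$ is the image of $G^0$ under $R_t$, and
\[
 F(t)=\int\phi_\sigma(\cdot-R_tx)\,G^0(\mathrm dx).
\]
For $x\in\B$ and $|\operatorname{Im}t|\le\eta$ we have $|\operatorname{Im}R_tx|\le\sinh\eta\le e^\eta-1=\sigma\sqrt\Lambda$. This proves \eqref{eqStrip}.

In both cases periodicity gives a Fourier series $F(t)=\sum_{j\in\mathbb Z}F_je^{ijkt}$. Shifting the contour of integration and using \eqref{eqStrip}, we get $\|F_j\|_{L^1}\le e^{\Lambda-|j|k\eta}$. Since $k\eta\ge A\Lambda$, it follows for large $A$ that
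\[
 \|F(0)-F(\pi/k)\|_{L^1}\le2\sum_{j\ne0}\|F_j\|_{L^1}\lesssim e^{-(A-1)\Lambda}=o(1/n).
\]
The total variation distance between the two laws of $(Y_1,\dots,Y_n)$ thus tends to zero. Under one of the two hypotheses, any estimator has loss at least $\delta/2$ with probability at least $1/3$. This completes the proof of Theorem~\ref{thmLower}. \qed

\appendix
\section{Appendix: Standard tools}

\emph{H\"older norms.} For $s>1$ and $\ell=\lceil s\rceil-1$, the norm $\|f\|_{C^s}$ is the maximum of the supremum norms of the partial derivatives of order at most $\ell$ and the $(s-\ell)$-H\"older constants of those of order $\ell$. If $h\le1$ and the derivatives of order $k\le\ell+1$ are $O(\delta h^{-k})$, then $\|f\|_{C^s}\lesssim\delta h^{-s}$.

\emph{Bernstein's inequality} \cite[Thm.~2.10]{BLM}. Let $\xi_1,\dots,\xi_n$ be independent copies of a real random variable $\xi$ with $\E|\xi|^k\le k!\,vK^{k-2}/2$ for all $k\ge2$. Then, with probability at least $1-2e^{-t}$,
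\begin{equation}\label{eqBernstein}
 \Big|\frac1n\sum_{j=1}^n\xi_j-\E\xi\Big|\le\sqrt{\frac{2vt}n}+\frac{Kt}n.
\end{equation}

\emph{Multiple hypotheses} \cite[Prop.~2.3 and Thm.~2.5]{Tsy}. Let $Q_0,\dots,Q_J$ be probability measures with $J\ge2$ and
\begin{equation}\label{eqFano}
 n\max_j\KL(Q_j,Q_0)\le\tfrac1{16}\log J.
\end{equation}
Then every test between them based on $n$ independent observations has maximal error probability at least a universal positive constant.

\emph{Cutoff functions.} For $m\ge1$ and $r>0$ there is a smooth $E:\R^d\to[0,1]$ that equals one on $[-4r,4r]^d$, is supported in $[-(2m+6)r,(2m+6)r]^d$ and satisfies
\begin{equation}\label{eqCutoff}
 \|\partial^\alpha E\|_\infty\le r^{-|\alpha|},\qquad|\alpha|\le m.
\end{equation}
The construction is classical and is usually attributed to Ehrenpreis. Convolve the indicator of $[-(m+5)r,(m+5)r]^d$ with $m$ copies of the uniform density on $[-r,r]^d$ and with a smooth density supported in $[-r,r]^d$. Each first partial derivative of the uniform density is a measure of total variation $1/r$. Placing each derivative on a different copy gives \eqref{eqCutoff}.

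\end{document}
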